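\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\LW}{\mathbf{L}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Stability of a point charge for Vlasov-Maxwell]{On the stability of a point charge for the relativistic Vlasov-Maxwell system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a relativistic plasma in three dimensions coupled to a point charge, which acts on the plasma through its Li\'enard-Wiechert field. For a repulsive charge of any size and initial velocity, and for small data with polynomial decay, we prove global existence, decay and modified scattering without any symmetry assumption. The charge may obey the Lorentz equation or the Lorentz-Dirac equation. Attractive charges are covered when the plasma starts on a compact set of escaping orbits. The previous result for this system required spherical symmetry, in which case the charge does not move and there is no radiation.
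\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A collisionless plasma with distribution function $f(t,x,v)$, $x,v\in\R^3$, interacting with a point charge $Q$ located at $z(t)$, is described by
\begin{equation}\label{VM}
\begin{split}
&\partial_tf+\hat v\cdot\nabla_xf+K_F\cdot\nabla_vf=0,\qquad F=G+Q\,\LW[z],\qquad G=(E,B),\\
&\partial_tE=\nabla\times B-4\pi j,\quad \partial_tB=-\nabla\times E,\quad \nabla\cdot E=4\pi\rho,\quad\nabla\cdot B=0.
\end{split}
\end{equation}
Here $\jp v=\sqrt{1+|v|^2}$, $\hat v=v/\jp v$, $(\rho,j)=\int(1,\hat v)f\,dv$, and $K_{(E,B)}(t,x,v)=E+\hat v\times B$ is the Lorentz force of a field. The Li\'enard-Wiechert field of a curve $Y$ is $\LW[Y]=(\mathsf e,n\times\mathsf e)$, where
\begin{equation}\label{LW}
\mathsf e(t,x)=\frac{(1-|U|^2)(n-U)}{R^2(1-n\cdot U)^3}+\frac{n\times((n-U)\times Y''(\tau))}{R(1-n\cdot U)^3}.
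\end{equation}
The retarded time $\tau$ is defined by $t-\tau=|x-Y(\tau)|=:R$, and $n=(x-Y(\tau))/R$, $U=Y'(\tau)$.

The charge is driven by the field of the plasma,
\begin{equation}\label{LD}
\begin{split}
&z'=\hat p,\qquad p'=\mu K_G(t,z,p)+\ell\,\big[\jp p\,p''+\mathcal R(p,p')\big],\\
&\mathcal R(p,b):=(\hat p\cdot b)b-\jp p^2\big(|b|^2-(\hat p\cdot b)^2\big)\hat p.
\end{split}
\end{equation}
For a charge of mass $M$ one has $\mu=Q/M$. If $\ell=0$ the charge does not act on itself, and \eqref{VM}--\eqref{LD} is the Vlasov-Maxwell point charge system of Breton \cite{Br2}. If $\ell=2Q^2/(3M)$ then \eqref{LD} is the Lorentz-Dirac equation \cite{Di}, which includes radiation reaction. The choice $\mu=\ell=0$ covers a fixed Coulomb center.

Without the point charge, small solutions were constructed by Glassey-Strauss \cite{GS2} for compactly supported data, and by Bigorgne \cite{Bi1}, Wang \cite{Wa} and Wei-Yang \cite{WY} without support assumptions. Their modified scattering was established in \cite{Bi2,PB,Br1}. The preprint \cite{OAI} treats global regularity for large data, but it requires bounded fields of finite energy and so excludes point charges.

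The electrostatic version of the problem is the plasma-charge model of Caprino-Marchioro \cite{CM}, whose Cauchy problem in three dimensions was solved by Marchioro-Miot-Pulvirenti \cite{MMP} in the repulsive case. For that model, stability of a repulsive charge was proved by Pausader-Widmayer \cite{PW} for radial data and by Pausader-Widmayer-Yang \cite{PWY} in general. Kepka-Widmayer \cite{KW} treated an attractive point mass, with radial data on hyperbolic orbits.

For the electromagnetic system, the only result we know is the theorem of Breton \cite{Br2}. It gives global existence and modified scattering for small spherically symmetric data and $Q>0$. Under this symmetry $B=0$, the charge stays at the origin, and its field is static. The general case was left open in \cite{Br2}, where it is expected that the momentum of the charge converges. We prove global existence and modified scattering in the general case, and confirm this expectation as $t\to+\infty$.

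\subsection{The main theorem}
The field $\LW[z]$ depends on the past of the charge, so this past is part of the data. We prescribe it as
\begin{equation}\label{past}
z(0)=0,\qquad p(0)=p_0,\qquad z'=\hat p,\quad p'(t)=b_-(t)+\theta e^t\quad\text{for }t\le0,
\end{equation}
where $b_-$ is a given Lipschitz function with $b_-(0)=0$. The vector $\theta=p'(0)$ has to be found.

By a \emph{solution} we mean a triple $(f,G,z)$ with the following properties. The field $G$ is Lipschitz on $[0,\infty)\times\R^3$ and $p'$ is Lipschitz on $\R$. The Maxwell equations and \eqref{LD} hold for $t>0$. Finally, $f(t)$ is the push-forward of $f_0$ by the volume preserving flow
\begin{equation}\label{char}
X'=\hat V,\qquad V'=K_F(t,X,V).
\end{equation}
In second order form \eqref{char} reads $X''=\mathcal A(F(t,X),X')$, where
\[
\mathcal A((E,B),U):=\sqrt{1-|U|^2}\,\big(E+U\times B-(U\cdot E)U\big).
\]

We use the weight $w(x,v):=\jp x+\jp v+|x|^{-1}$ and the norms
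\begin{align*}
\|G\|_{\mathcal G}&:=\operatorname*{ess\,sup}_{t\ge0,\,x\in\R^3}\ \jp{t+|x|}\big\{\jp{t-|x|}|G|+\jp{t-|x|}^{3/2}|\nabla_{t,x}G|\big\},\\
\|b\|_{\mathcal P}&:=\operatorname*{ess\,sup}_{t\geq0}\ \jp t^2\{|b|+|b'|\}.
\end{align*}
For $|U_0|<1$ let $\mathbf C_{U_0}(U):=\LW[s\mapsto sU_0](1,U)$. This is the field at time $1$ of a unit charge that moves with constant velocity $U_0$.

\begin{theorem}\label{main}
Let $Q>0$, $\mu\in\R$, $\ell\ge0$ and $p_0\in\R^3$. There are $N,\delta,\overline\ep>0$, depending only on these parameters, with the following property. Let $f_0\in C^1(\R^6)$ and $G_0=(E_0,B_0)\in C^2(\R^3)$ satisfy $\nabla\cdot E_0=4\pi\int f_0\,dv$ and $\nabla\cdot B_0=0$. Put $q=\iint f_0$, and assume that for some $\ep\le\overline\ep$
\begin{equation}\label{data}
\begin{split}
&w^N(|f_0|+|\nabla_{x,v}f_0|)\le\ep,\qquad\qquad \jp t^2(|b_-|+|b_-'|)\le\ep,\\
&\jp x^{5/2+|\alpha|}\big|\partial^\alpha\big(E_0-qx\jp x^{-3},\,B_0\big)\big|\le\ep\quad\text{for }|\alpha|\le2.
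\end{split}
\end{equation}

(i) There is exactly one pair, consisting of $\theta\in\R^3$ and a global solution of \eqref{VM}--\eqref{past} with data $(f_0,G_0)$, such that $\|G\|_{\mathcal G}\le\delta$ and $\|p'\|_{\mathcal P}\le\delta$. This solution satisfies
\begin{equation}\label{decay}
\|G\|_{\mathcal G}+\|p'\|_{\mathcal P}\lesssim\ep,\qquad\int|f(t,x,v)|\,dv\lesssim\frac{\ep}{\jp{t+|x|}^3}\min\Big(1,\frac{|x-z(t)|}{\jp t}\Big).
\end{equation}

(ii) The charge has a final velocity $U_*$, and the characteristic starting at $(x,v)$, $x\ne0$, has a final velocity $U_\infty(x,v)\neq U_*$. For $|U|<1$ define
\begin{equation}\label{Finf}
G_\infty(U):=\iint f_0(x,v)\,\mathbf C_{U_\infty(x,v)}(U)\,dxdv,\qquad F_\infty:=G_\infty+Q\,\mathbf C_{U_*}.
\end{equation}
Then $t^2G(t,tU)=G_\infty(U)+O(\ep t^{-1/2})$ locally uniformly in $|U|<1$. Moreover, there are $z_*\in\R^3$ and a function $f_\infty$ such that, as $t\to\infty$,
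\begin{gather}
z(t)=tU_*-\mu\log t\ \mathcal A(G_\infty(U_*),U_*)+z_*+O(t^{-1/4}),\label{zas}\\
f\big(t,\,x+t\hat v-\log t\ \mathcal A(F_\infty(\hat v),\hat v),\,v\big)\to f_\infty(x,v)\quad\text{in }L^k(\R^6),\ 1\le k<\infty.\label{fas}
\end{gather}
\end{theorem}

An attractive charge has bound orbits, so the support of $f_0$ has to be restricted. We call $(x,v)$ \emph{escaping} if its characteristic in the unperturbed field $Q\,\LW[s\mapsto s\hat p_0]$ exists for all $t\ge0$ and satisfies $\liminf_{t\to\infty}|X(t)-t\hat p_0|/t>0$. When $p_0=0$, conservation of energy and angular momentum shows that this holds if $\jp v+Q/|x|>1$ and $|x\times v|>|Q|$.

\begin{theorem}\label{attr}
Let $Q<0$ and let $\mathcal K$ be a compact set of escaping points. The conclusions of Theorem \ref{main} hold for data with $\operatorname{supp}f_0\subset\mathcal K$ and for characteristics starting in $\mathcal K$. The constants now also depend on $\mathcal K$.
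\end{theorem}

\begin{remark}
(i) If $\ell=0$ then $\theta=\mu(E_0(0)+\hat p_0\times B_0(0))$. In this case \eqref{past} allows any small past acceleration that matches the equation at $t=0$.

(ii) If $\ell>0$, the linearization of \eqref{LD} has three exponentially growing modes, the runaway solutions. The theorem selects the one value of $\theta$ for which the solution stays small. For a charge in a given external field, the corresponding set of data is the critical manifold described by Spohn \cite{Sp}.

(iii) The plasma may contain arbitrarily fast particles and may come arbitrarily close to the charge. We do not compute $N$. Our hypotheses on $f_0$ are pointwise, whereas those of \cite{Br2} are in weighted $W^{1,1}$ spaces. Uniqueness is asserted only among small solutions.
\end{remark}

\subsection{Overview of the proof}
The papers \cite{PW,PWY,KW,Br2} use action-angle variables for the Kepler problem. We work instead in the rest frame of the charge at the retarded time, where the singular part of $\LW[z]$ is exactly electrostatic. In this frame we prove energy and virial estimates for each characteristic, in the spirit of the relative energy method of \cite{CM,MMP}.

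By \eqref{LW} and \eqref{LD}, the field felt by the plasma contains the trace of $G$ on a curve. We therefore estimate $G$ pointwise, using the Glassey-Strauss representation \cite{GS1}. We split $f_0$ into pieces on which $w\approx W$ and allow each estimate to lose a power of $W$. The derivatives of the flow may be exponentially large in a power of $W$, but they enter the bound for $\nabla G$ only through a logarithm, as in \cite{GS1}.

When $\ell>0$ the acceleration of the charge depends on the future. For this reason we construct the solution by a contraction on the whole half-line $t\geq 0$.

\subsection{Nonlinear effects}
\subsubsection{Close encounters} A particle of energy $W$ can come within distance $1/W$ of the charge, where $|\nabla F|\approx W^3$. A direct use of Gronwall's inequality would amplify perturbations by a factor exponential in a power of $W$. Polynomial decay of $f_0$ cannot absorb such a factor in the contraction estimate. Two monotonicity formulas (Lemma \ref{encounter}) show that the amplification is only polynomial.

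\subsubsection{The long-range field} Inside the light cone $F(t,tU)\approx t^{-2}F_\infty(U)$. Integrating this twice along a ray gives the logarithms in \eqref{zas}--\eqref{fas}. Such corrections are known for Vlasov equations \cite{CK,IPWW,Bi2}. They correspond to the phase correction of Ionescu-Pausader \cite{IP}, who integrate the interior part of a wave generated by a massive field along the rays of that field.

\subsection{Organization} Section \ref{sec2} reduces Theorem \ref{main} (i) to a statement about an iteration map, and section \ref{sec3} contains linear estimates. Sections \ref{sec4}--\ref{sec6} estimate, in turn, the characteristics, the distribution function, and the field and the charge. Theorem \ref{main} (ii) is proved in section \ref{sec7} and Theorem \ref{attr} in section \ref{sec8}.

\section{Function spaces and the main proposition}\label{sec2}

\subsection{Notation and the dyadic decomposition}
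Until section \ref{sec8} we assume $Q>0$. We always have $\ep\le\delta\ll1$. The constants $c,C$ and those in $\lesssim$ may depend on $Q,\mu,\ell,p_0$, but not on $\ep,\delta,N$.

Let $W$ range over $\{1,2,4,\ldots\}$. Fix a smooth function $\varphi$ supported in $[1,4]$ with $\sum_W\varphi(w/W)=1$ for $w\geq2$, and set
\[
f_{0,W}:=\varphi(w/W)f_0,\qquad\Omega_W:=\{w<5W\},\qquad\ep_W:=\ep W^{-N}.
\]
We write
\[
A_1\preceq A_2\qquad\text{if}\qquad A_1\le CW^CA_2.
\]
Thus $|f_{0,W}|+|\nabla f_{0,W}|\preceq\ep_W$. Only finitely many exponents $C$ occur in the paper, and we take $N$ so large that $\sum_WW^C\ep_W\lesssim\ep$ for all of them.

Bounds on derivatives of Lipschitz functions are bounds on local Lipschitz constants. Differential inequalities for variations of characteristics are obtained by considering differences of nearby characteristics on a bounded time interval and passing to the limit.

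\subsection{The main proposition}
A pair $(G,b)$ is \emph{admissible} if $\|G\|_{\mathcal G}\le\delta$ and $\|b\|_{\mathcal P}\le\delta$. The admissible pairs form a convex set, which is complete for the distance
\[
\dd\big((G^0,b^0),(G^1,b^1)\big):=\sup_{t\ge0}e^{-\lambda t}\big\{\|(G^1-G^0)(t)\|_{L^\infty}+|(b^1-b^0)(t)|\big\},
\]
where $\lambda:=(1+4\ell\jp{p_0})^{-1}$.

Given an admissible pair, define $p,z$ by \eqref{past} with $\theta=b(0)$, and by $p'=b$, $z'=\hat p$ for $t\geq0$. For all $t\in\R$,
\begin{equation}\label{zb}
|p-p_0|\lesssim\delta,\qquad\jp p\le2\jp{p_0},\qquad |z'|\le 1-c,\qquad|z''|+|z'''|\lesssim\delta\jp t^{-2}.
\end{equation}
Let $F=G+Q\LW[z]$, and let $f,f_W$ be the push-forwards of $f_0,f_{0,W}$ by \eqref{char}. Let $\widetilde G$ solve the Maxwell equations with the sources of $f$ and the data $G_0$. Finally, let $\widetilde b$ be the bounded solution on $[0,\infty)$ of
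\begin{equation}\label{btilde}
\widetilde b-\ell\jp p\,\widetilde b'=h,\qquad h:=\mu K_{\widetilde G}(t,z,p)+\ell\,\mathcal R(p,b).
\end{equation}

\begin{proposition}\label{prop}
If $\delta$ is small enough, the map $(G,b)\mapsto(\widetilde G,\widetilde b)$ is well defined on admissible pairs. The function $f$ satisfies the bound in \eqref{decay}, and
\begin{equation}\label{improved}
\|\widetilde G\|_{\mathcal G}\lesssim\ep,\qquad\|\widetilde b\|_{\mathcal P}\lesssim\ep+\delta\|b\|_{\mathcal P}.
\end{equation}
The map is Lipschitz for $\dd$, with constant $O(\delta)$.
\end{proposition}

For $\delta$ small and $\overline\ep\ll\delta$, the map is a contraction of the admissible set. Its fixed points are precisely the solutions in Theorem \ref{main} (i), and \eqref{improved} gives \eqref{decay}. So Theorem \ref{main} (i) follows from Proposition \ref{prop}.

To prove the Lipschitz bound we join two admissible pairs at distance $\dd$ by a segment $(G^\eta,b^\eta)$, $\eta\in[0,1]$, and estimate $\partial_\eta$ of each quantity. We omit the index $\eta$.

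\section{Some lemmas}\label{sec3}

The first lemma applies both to the point charge and to the particles of the plasma.

\begin{lemma}\label{LWlem}
Let $Y$ be a curve with $Y''$ Lipschitz and $1-|Y'|\succeq1$, possibly depending on a parameter $\eta$. Put $\Lambda:=R^{-3}+R^{-2}|Y''|+R^{-1}(|Y''|^2+|Y'''|)$. Then $|\nabla_{t,x}R|\preceq1$, $|\partial_\eta R|\preceq|\partial_\eta Y|$, and
\begin{align}
&|\LW[Y]|\preceq R^{-2}+R^{-1}|Y''|,\qquad\qquad|\nabla_{t,x}\LW[Y]|\preceq\Lambda,\label{LW1}\\
&|\partial_\eta\LW[Y]|\preceq\Lambda|\partial_\eta Y|+(R^{-2}+R^{-1}|Y''|)|\partial_\eta Y'|+R^{-1}|\partial_\eta Y''|.\label{LW2}
\end{align}
The right-hand sides are evaluated at the retarded time. For $Y=z$ the bounds hold with $\lesssim$ in place of $\preceq$, and
\begin{equation}\label{ret}
R\approx|x-z(t)|,\qquad\jp\tau\approx\jp{t-|x|}.
\end{equation}
\end{lemma}

\begin{proof}
Differentiating $t-\tau=|x-Y(\tau)|$ gives
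\[
(1-n\cdot U)\,d\tau=dt-n\cdot dx+n\cdot\partial_\eta Y\,d\eta.
\]
This bounds the derivatives of $\tau$ and $R$. Those of $n$ are larger by a factor $R^{-1}$. By \eqref{LW}, $\LW[Y]=R^{-2}L_0(n,U)+R^{-1}L_1(n,U)Y''$, where $L_0,L_1$ and their derivatives are bounded by powers of $(1-|U|)^{-1}$. The chain rule gives \eqref{LW1}--\eqref{LW2}. For \eqref{ret} we use $|z(t)-z(\tau)|\le(1-c)R$ and $|t-|x|-\tau|\le|z(\tau)|\le(1-c)|\tau|$.
\end{proof}

\begin{lemma}\label{free}
Let $G^{\rm fr}$ solve the free wave equation with data $G^{\rm fr}(0)=G_0$ and $\partial_tG^{\rm fr}(0)=(\nabla\times B_0,-\nabla\times E_0)$. With $m:=\jp{t-|x|}$,
\[
m|G^{\rm fr}|+m^2|\nabla_xG^{\rm fr}|+m^{3/2}|G^{\rm fr}|\one_{|x|<t-1}\lesssim\ep\jp{t+|x|}^{-1}.
\]
\end{lemma}

\begin{proof}
Suppose that $|g_0|\le\jp x^{-k}$ and $|\nabla g_0|+|g_1|\le\jp x^{-k-1}$, with $k>1$. By Kirchhoff's formula, the free wave with data $(g_0,g_1)$ is bounded by
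\[
\frac{C}{\min(t,|x|)}\int_{|t-|x||}^{t+|x|}\jp s^{-k}\,ds\lesssim\jp{t+|x|}^{-1}m^{1-k}.
\]
The cases $k=2$ and $k=3$ bound the first two terms.

For the third, let $\phi$ be smooth and radial, with $\phi=-q/|x|$ for $|x|\ge1$ and $\|\phi\|_{C^3}\lesssim\ep$. The free wave with data $(\phi,0)$ is
\[
\frac{(|x|+t)\phi(|x|+t)+(|x|-t)\phi(||x|-t|)}{2|x|},
\]
which vanishes for $|x|\le t-1$. In this region we may therefore subtract $\nabla\phi$ from $E_0$ and use $k=5/2$.
\end{proof}

We will see that the particles of $f_W$ stay in the set
\[
\Sigma_W:=\{(s,y):\ s\ge0,\ |y|\le5W+(1-c_1W^{-2})s\},
\]
for a small constant $c_1>0$. The next lemma describes its intersection with a backward light cone.

\begin{lemma}\label{cone}
Fix $(t,x)$, let $m=\jp{t-|x|}$, and suppose that the set
\[
\mathcal C:=\{y:\ (t-|x-y|,y)\in\Sigma_W\}
\]
is not empty. Then $m\le\jp{t+|x|}\preceq\jp t$, and $m\preceq\jp{t-|x-y|}\preceq m$ on $\mathcal C$. For $k\in\{1,2\}$ and $0<\kappa\le1/2$,
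\[
\int_{\mathcal C}\frac{dy}{|x-y|^k}\preceq\frac{m^3}{\jp t^k},\qquad\int_{\mathcal C\cap\{|x-y|\ge\kappa\}}\frac{dy}{|x-y|^3}\preceq\frac{m^3}{\jp t^3}\log\frac{\jp t}{\kappa}.
\]
\end{lemma}

\begin{proof}
Let $y\in\mathcal C$ and $s=t-|x-y|$. Since $|t-|x|-s|\le|y|$, we have
\[
c_1W^{-2}s-5W\le t-|x|\le2s+5W.
\]
This gives the pointwise claims and $|y|\preceq m$. In particular $|\mathcal C|\preceq m^3$, which bounds the part of the integrals where $|x-y|\ge\jp t/2$. If some $y\in\mathcal C$ has $|x-y|<\jp t/2$, then $\jp s\ge\jp t/2$ and so $\jp t\preceq m$. In this case we integrate over the whole ball $|x-y|<\jp t/2$.
\end{proof}

\section{Energy estimates along characteristics}\label{sec4}

In this section $(G,b)$ is admissible and $(X,V)$ is a characteristic starting in $\Omega_W$.

\subsection{The retarded frame}
We use the Minkowski product of signature $(-,+,+,+)$ and the classical retarded coordinates of the charge. Let $\tau$ be the retarded time of $(t,X(t))$ with respect to $z$. Let $u=(\jp p,p)$ and $a=\jp pu'$ be the four-velocity and four-acceleration of the charge at time $\tau$. Write
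\begin{equation}\label{frame}
(t,X(t))-(\tau,z(\tau))=rk,\qquad k\cdot k=0,\quad k\cdot u=-1.
\end{equation}
The components of $u$ and $k$ are bounded, $r\approx R\approx|X-z(t)|$, and $|a|\lesssim\delta\jp\tau^{-2}$.

With $P=(\jp V,V)$ define
\[
\Gamma:=-u\cdot P,\qquad\sigma:=-k\cdot P,\qquad\Pi:=\Gamma-\sigma,\qquad\Pi_\perp:=(\Gamma^2-1-\Pi^2)^{1/2}.
\]
In the rest frame of $u$, the numbers $\Gamma\approx\jp V$, $\Pi$ and $\Pi_\perp$ are the energy, the radial momentum and the size of the tangential momentum of the particle. Since $\sigma(\Gamma+\Pi)=1+\Pi_\perp^2$,
\begin{equation}\label{sig}
(2\Gamma)^{-1}\le\sigma\le2\Gamma,\qquad\Pi_\perp\le\sigma\Gamma.
\end{equation}

A dot denotes the derivative $\jp V\,d/dt$ in the proper time of the particle. In the rest frame of $u$ the first term of \eqref{LW} is the Coulomb field, so \eqref{char} becomes
\[
\dot P=\frac Q{r^2}\big[u\,(k\cdot P)-k\,(u\cdot P)\big]+\Phi P.
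\]
The antisymmetric tensor $\Phi$ collects $G$ and the radiation term of $Q\LW[z]$. It satisfies $|\Phi|\lesssim|G|+|a|/r$.

Differentiate \eqref{frame} and take products with $k$, $u$ and $P$. The first product shows that the proper time of the charge has derivative $\sigma$. Hence $\dot u=\sigma a$ and $\tau'\approx\sigma/\Gamma$. The second and third give $\dot r$ and $\dot k\cdot P=\Pi_\perp^2/r-\sigma^2a\cdot k$. We obtain
\begin{equation}\label{ODE}
\begin{split}
\dot r&=\Pi-r\sigma\,a\cdot k,\\
\dot\Gamma&=\frac{Q\Pi}{r^2}+O\big((\sigma|a|+|\Phi|)\sqrt{\Gamma^2-1}\,\big),\\
\dot\sigma&=-\frac{\Pi_\perp^2}{r}-\frac{Q\sigma}{r^2}+O\big(\sigma^2|a|+|\Phi|(\sigma+\Pi_\perp)\big).
\end{split}
\end{equation}
The error in the second line is $-\sigma a\cdot P-u\cdot\Phi P$, and $a\cdot u=u\cdot\Phi u=0$. The error in the third line is $\sigma^2a\cdot k-k\cdot\Phi P$. To bound it we used $k\cdot\Phi k=0$ and $P=\Pi k+\sigma u+P_\perp$, where $|P_\perp|\lesssim\Pi_\perp$.

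The errors are measured by
\[
\nu(t):=\jp t^{-2}+\jp\tau^{-2}\tau',\qquad\int\nu\,dt\le2\pi.
\]
If $R=t-\tau\le\jp t/2$ then $\jp\tau\ge\jp t/2$, and otherwise $r\gtrsim\jp t$. With \eqref{ret} this gives $|\Phi|\lesssim\delta\jp t^{-1}\jp\tau^{-1}+\delta\jp t^{-2}r^{-1}$. By \eqref{sig} we have $\tau'\gtrsim\Gamma^{-2}$, so
\[
\jp t^{-1}\jp\tau^{-1}\le\Gamma\jp t^{-2}+\Gamma^{-1}\jp\tau^{-2}\lesssim\Gamma\nu.
\]
Therefore
\begin{equation}\label{err}
\frac{\sigma|a|}\Gamma\lesssim\delta\nu,\qquad|\Phi|\lesssim\delta\,\Gamma\nu+\frac{\delta\,\one_{r<1}}{\jp t^2\,r},\qquad|\Phi|\lesssim\delta+\frac{\delta\,\one_{r<1}}r.
\end{equation}

\subsection{Escape from the charge}
Define the relative energy $H:=\Gamma-1+Q/r>0$.

\begin{proposition}\label{escape}
The characteristic exists for all $t\geq0$, stays in $\Sigma_W$, and satisfies
\begin{equation}\label{esc}
1+H(t)\approx1+H(0)\lesssim W,\qquad\jp{V(t)}\lesssim W,\qquad|X(t)-z(t)|\succeq\jp t.
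\end{equation}
On a ball centered at $X(t)$, of radius $\succeq\jp t$, we have
\begin{equation}\label{tube}
|F|\preceq\jp t^{-2},\qquad|\nabla_{t,x}F|\preceq\jp t^{-5/2}.
\end{equation}
In particular $|X''|\preceq\jp t^{-2}$ and $|X'''|\preceq\jp t^{-5/2}$.
\end{proposition}

\begin{proof}
{\bf Step 1: the upper bound for $H$.} The Coulomb terms in \eqref{ODE} cancel, so
\begin{equation}\label{Hdot}
|\dot H|\lesssim(\sigma|a|+|\Phi|)\sqrt{\Gamma^2-1}+\sigma|a|/r.
\end{equation}
By \eqref{err}, $|H'|\lesssim\delta\nu(1+H)$. This proves the first bound in \eqref{esc}. It follows that $\jp V\lesssim W$ and $r\gtrsim W^{-1}$. Thus the characteristic is global, and it stays in $\Sigma_W$ if $c_1$ is small.

{\bf Step 2: the lower bound for $H$.} For $t\ge T_1:=CW^3$ we have $\tau\succeq t$ and $r\lesssim t$, and so $|a|+|\Phi|\preceq t^{-2}$. Also $\sqrt{\Gamma^2-1}+1/r\preceq\sqrt H$. Hence \eqref{Hdot} gives $|(\sqrt H)'|\le At^{-2}$, with $A\preceq1$. On the other hand, $\sqrt{H(t)}\ge\sqrt{Q/r}\ge ct^{-1/2}$. We use this at the time $T_2:=\max(T_1,(2A/c)^2)$ and find that
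\[
\sqrt{H(t)}\ge cT_2^{-1/2}-AT_2^{-1}\ge\tfrac c2T_2^{-1/2}\succeq1\qquad\text{for }t\ge T_2.
\]

{\bf Step 3: the virial estimate.} For $t\ge T_2$, \eqref{ODE} gives
\[
(r\Pi)^{\textstyle\cdot}=\Gamma^2-1+\frac{Q\Gamma}r+O(W^Ct^{-1})\ge H-CW^Ct^{-1}.
\]
So $(r\Pi)'\succeq1$ for $t\ge T_3$, where $T_3\preceq1$. Since $|r\Pi|(T_3)\preceq1$ and $|\Pi|\lesssim W$, we get $r\succeq t$ for $t\ge T_4$, where $T_4\preceq1$. For $t\le T_4$ we have $r\gtrsim W^{-1}\succeq\jp t$. This completes \eqref{esc}.

On $\Sigma_W$ we also have $\jp{t-|x|}\succeq\jp t$. Therefore $R\succeq\jp t$ and $\jp\tau\succeq\jp t$ on a ball of radius $\succeq\jp t$ about $X(t)$. Now \eqref{tube} follows from admissibility, \eqref{zb} and \eqref{LW1}.
\end{proof}

\subsection{Close encounters}

\begin{lemma}\label{encounter}
Let $r_0\ge1$, and let $\delta$ be small in terms of $r_0$. For $0\le t_1\le t_2$,
\[
\int_{t_1}^{t_2}\one_{r<r_0}\Big(\frac1r+\frac1{\Gamma r^2}\Big)\,dt\le C(r_0)\big[\log(2W)+\delta(t_2-t_1)\big].
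\]
\end{lemma}

\begin{proof}
Constants in this proof may depend on $r_0$. The radial velocity $\beta:=\Pi/\Gamma=1-\sigma/\Gamma$ lies in $(-1,1)$. By \eqref{ODE},
\[
\dot\beta=\frac{\Pi_\perp^2}{\Gamma r}+\frac{Q(1+\Pi_\perp^2)}{\Gamma^2r^2}+O(\sigma|a|+|\Phi|).
\]
Let $\phi(r):=\log\big(e+(1+H(0))\min(r,r_0)\big)$. Since $1+H(0)\approx\Gamma+Q/r$, along the characteristic we have
\[
1\le\phi\lesssim\min(\Gamma,\log(2W)),\qquad\partial_r\phi\approx\one_{r<r_0}/r.
\]
It follows that
\[
(\phi\beta)^{\textstyle\cdot}\ge c\one_{r<r_0}\Big(\frac{\Gamma^2-1}{\Gamma r}+\frac1{\Gamma^2r^2}\Big)-C\phi(\sigma|a|+|\Phi|).
\]
For $r<r_0$ the first bracket is $\gtrsim\Gamma/r$. Indeed, its first term suffices if $\Gamma\ge2$ and its second if $\Gamma\le2$. We divide by $\jp V$ and use \eqref{err} to get
\[
(\phi\beta)'\ge(c-C\delta)\one_{r<r_0}/r-C\delta\log(2W)\,\nu.
\]
Hence
\begin{equation}\label{mor1}
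\int_0^\infty\one_{r<r_0}\,r^{-1}\,dt\lesssim\log(2W).
\end{equation}

Next, the last line of \eqref{ODE}, together with \eqref{sig} and \eqref{err}, gives
\[
-(\log\sigma)'\ge\frac c{\Gamma r^2}-C\delta\nu-C|\Phi|.
\]
We have $|\log\sigma|\lesssim\log(2W)$ by \eqref{sig}. The last bound in \eqref{err} and \eqref{mor1} give $\int_{t_1}^{t_2}|\Phi|\,dt\lesssim\log(2W)+\delta(t_2-t_1)$. Integration over $[t_1,t_2]$ completes the proof.
\end{proof}

\section{Bounds on the distribution function}\label{sec5}

\subsection{Dispersion}
Let $D=X_1-X_2$ be the difference of two characteristics starting in $\Omega_W$. There is $A$, with $1\le A\preceq1$, such that
\begin{equation}\label{Deq}
|D''(s)|\le A\big(\jp s^{-5/2}|D(s)|+\jp s^{-2}|D'(s)|\big).
\end{equation}
Indeed, if $X_2(s)$ lies in the ball of Proposition \ref{escape} about $X_1(s)$, we use the gradient bound in \eqref{tube}. Otherwise $|D(s)|\succeq\jp s$, and the bound on $|F|$ suffices.

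\begin{lemma}\label{density}
There is $A_1$, with $1\le A_1\preceq1$, such that
\[
\int|f_W(t,x,v)|\,dv\preceq\ep_W\jp t^{-3},\qquad|\nabla_{x,v}f_W(t)|\le\ep_W(2+t)^{A_1}.
\]
\end{lemma}

\begin{proof}
For the first bound it suffices to show that $D(t)=0$ implies $|D'(t)|\preceq\jp t^{-1}$. Let $T=(256A)^2$. We may assume that $t\ge2T$ and that $d_1:=|D'(t)|>0$. Put $d_0:=|D(T)|\preceq1$ and
\[
S:=\sup_{T\le s\le t}\frac{s^{3/2}|D''(s)|}{d_1+d_0/s}.
\]
For $s\in[T,t]$, two integrations give
\begin{gather*}
|D'(s)-D'(t)|\le2Ss^{-1/2}(d_1+d_0/s),\\
|D(s)-D(T)-(s-T)D'(t)|\le4ST^{-1/2}(d_1s+d_0).
\end{gather*}
Inserting these bounds in \eqref{Deq} yields $S\le2A(1+4ST^{-1/2})$. Hence $S\le4A$ and $4ST^{-1/2}\le1/16$. At $s=t$ the second inequality becomes $(t-T)d_1\le d_0+(d_1t+d_0)/16$. Thus $d_1\le3d_0/t$, as required.

By \eqref{tube}, a variation $(\xi,\zeta)$ of $(X,V)$ with respect to the initial point satisfies $|\mathcal N'|\preceq\jp s^{-1}\mathcal N$, where $\mathcal N=\jp s^{-1}|\xi|+|\zeta|$. Gronwall's inequality gives the second bound.
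\end{proof}

On the support of $f_W$ we have $\jp{t+|x|}\preceq\jp t\preceq|x-z(t)|$. Summation over $W$ proves the bound for $f$ in \eqref{decay}. Each $f_W$ is Lipschitz and supported away from the charge, and the sum solves the Vlasov equation in the sense of distributions. In particular $\partial_t\rho+\nabla\cdot j=0$, so $\widetilde G$ is well defined.

\subsection{Dependence on the field}

\begin{lemma}\label{variation}
Along a segment of admissible pairs, the characteristics starting in $\Omega_W$ satisfy
\[
|(\partial_\eta F)(t,X(t))|+|\partial_\eta X|+|\partial_\eta X'|+|\partial_\eta X''|\preceq\dd\,e^{\lambda t}.
\]
Moreover, $|\partial_\eta f_W(t)|\preceq\ep_W(2+t)^{A_1}\dd\,e^{\lambda t}$.
\end{lemma}

\begin{proof}
The retarded time of $(t,X(t))$ lies in $[-CW,t]$. On this interval $\partial_\eta z$, $\partial_\eta z'$ and $\partial_\eta z''$ are $\preceq\dd\,e^{\lambda t}$. Since $R\succeq1$, the bound for $\partial_\eta F$ follows from \eqref{LW2}.

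Let $\xi=\partial_\eta X$ and $\zeta=\partial_\eta V$; both vanish at $t=0$. By \eqref{LW1} we have $|F|\lesssim r^{-2}+\delta$ and $|\nabla F|\lesssim r^{-3}+\delta$. Thus
\[
|\xi'|\lesssim\frac{|\zeta|}\Gamma,\qquad|\zeta'|\lesssim(r^{-3}+\delta)|\xi|+(r^{-2}+\delta)\frac{|\zeta|}\Gamma+|\partial_\eta F|.
\]
Set $\mathcal N:=|\zeta|+r_0^{1/2}\min(r,r_0)^{-2}|\xi|$. For $r<r_0$ we have $|r'|\lesssim1+\delta r_0$ by \eqref{ODE}. Treating the regions $r\geq r_0$ and $r<r_0$ separately, we find
\[
\mathcal N'\le\Big[C\big(r_0^{-3/2}+\delta r_0^{3/2}\big)+C(r_0)\one_{r<r_0}\Big(\frac1r+\frac1{\Gamma r^2}\Big)\Big]\mathcal N+C|\partial_\eta F|,
\]
where $C$ does not depend on $r_0$.

Fix $r_0$ so that $Cr_0^{-3/2}\le\lambda/4$, and then take $\delta$ small. By Lemma \ref{encounter}, the integral of the square bracket over $[s,t]$ is at most $\lambda(t-s)/2+C\log(2W)$. Therefore
\[
\mathcal N(t)\preceq\int_0^te^{\lambda(t-s)/2}\,\dd\,e^{\lambda s}\,ds\preceq\dd\,e^{\lambda t}.
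\]
This bounds $\partial_\eta X$ and $\partial_\eta X'$. The equation $X''=\mathcal A(F,X')$ and \eqref{tube} then bound $\partial_\eta X''$. The last claim follows from Lemma \ref{density}, because $f_W(t,X(t),V(t))$ does not depend on $\eta$.
\end{proof}

\section{Bounds on the field and on the point charge}\label{sec6}

\subsection{The representation formula}
We use a Lagrangian form of the formula of Glassey-Strauss \cite{GS1}. Let $X_{y,v}$ be the characteristic starting at $(y,v)$. In this section $\tau,R,n$ refer to this curve and to a point $(t,x)$. Note that $\tau>0$ if and only if $|x-y|<t$.

For any function $\psi$,
\begin{multline}\label{change}
\iint_{|x-y|<t}f_{0,W}(y,v)\,\psi(\tau,X_{y,v}(\tau),V_{y,v}(\tau))\,dydv\\
=\iint_{|x-y|<t}\Big(1-\frac{x-y}{|x-y|}\cdot\hat v\Big)(f_W\psi)(t-|x-y|,y,v)\,dydv.
\end{multline}
Indeed, the flow preserves volume, so both sides equal the flux of $f_W\psi$ through the backward light cone of $(t,x)$. The same identity holds with $|f_{0,W}|$ and $|f_W|$.

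By \eqref{change}, the retarded potentials of the sources of $f_W\one_{t>0}$ are
\[
(\mathsf A_0,\mathsf A)(t,x)=\iint\one_{|x-y|<t}\,f_{0,W}(y,v)\,\frac{(1,X_{y,v}'(\tau))}{R\,(1-n\cdot X'_{y,v}(\tau))}\,dydv.
\]
Their field $G_W:=(-\nabla\mathsf A_0-\partial_t\mathsf A,\nabla\times\mathsf A)$ equals $I_W+J_W$, where
\begin{align*}
I_W&=\frac1t\int_{|x-y|=t}\int f_{0,W}(y,v)\,\frac{(n-\hat v,\,-n\times\hat v)}{1-n\cdot\hat v}\,dv\,dS_y,\\
J_W&=\iint_{|x-y|<t}f_{0,W}(y,v)\,\LW[X_{y,v}](t,x)\,dydv.
\end{align*}
The term $I_W$ comes from differentiating the indicator function. The Maxwell equations imply
\[
(\partial_t^2-\Delta)(\widetilde E\one_{t>0})=-4\pi\big[\nabla(\rho\one_{t>0})+\partial_t(j\one_{t>0})\big]+E_0\,\delta_{t=0}'+(\nabla\times B_0)\,\delta_{t=0},
\]
and a similar identity for $\widetilde B$. Hence
\begin{equation}\label{rep}
\widetilde G=G^{\rm fr}+\sum_WG_W.
\end{equation}

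\subsection{The bounds on $\widetilde G$}

\begin{lemma}\label{field}
With $m=\jp{t-|x|}$,
\[
m|G_W|+m^{3/2}|\nabla_xG_W|\preceq\ep_W\jp{t+|x|}^{-1},\qquad|\partial_\eta G_W|\preceq\ep_W\,\dd\,e^{\lambda t}.
\]
\end{lemma}

\begin{proof}
We may assume that the set $\mathcal C$ of Lemma \ref{cone} is not empty. Then $m\le\jp{t+|x|}\preceq\jp t$.

{\bf Step 1: the term $I_W$.} It vanishes unless $m\preceq1$, and it does not depend on $\eta$. The part of the sphere $|x-y|=t$ on which $|y|\le4W$ has area $\lesssim\min(t^2,W^2)$. After the substitution $y=x-tn$, derivatives in $x$ fall on $f_{0,W}$. So $|I_W|+|\nabla_xI_W|\preceq\ep_W\jp t^{-1}$, which suffices.

{\bf Step 2: the size of $J_W$.} Let $\kappa:=(2+t)^{-A_1-3}$. By \eqref{change} and Lemmas \ref{cone} and \ref{density},
\begin{equation}\label{ints}
\begin{split}
&\iint_{|x-y|<t}|f_{0,W}|\,R^{-k}\,dydv\preceq\ep_W\jp t^{-k},\qquad k=1,2,\\
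&\iint_{|x-y|<t}|f_{0,W}|\,R^{-3}\one_{R\ge\kappa}\,dydv\preceq\ep_W\jp t^{-3}\log(2+t).
\end{split}
\end{equation}
In the second line we used $A_1\preceq1$. At the retarded time, $|X''|\preceq m^{-2}$ and $|X'''|\preceq m^{-5/2}$, by Proposition \ref{escape} and Lemma \ref{cone}. Therefore \eqref{LW1} gives
\[
|J_W|\preceq\ep_W(\jp t^{-2}+\jp t^{-1}m^{-2})\preceq\ep_W\jp t^{-1}m^{-1}.
\]

To estimate derivatives, fix a smooth function $\chi$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. We write $J_W=J^{\rm near}+J^{\rm far}$ by inserting $\chi(R/\kappa)$ and $1-\chi(R/\kappa)$.

{\bf Step 3: the near part.} We apply \eqref{change}, express $X''$ as $\mathcal A(F,\hat v)$, and use $x-y$ as the variable of integration. Then $x$ and $\eta$ appear only in $f_W$ and $F$. The kernel is $\preceq R^{-2}$ and is supported in $R\le2\kappa$. By \eqref{tube} and Lemmas \ref{density} and \ref{variation},
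\[
|\nabla_xJ^{\rm near}|\preceq\kappa\,\ep_W(2+t)^{A_1}\preceq\ep_W\jp t^{-3},\qquad|\partial_\eta J^{\rm near}|\preceq\ep_W\,\dd\,e^{\lambda t}.
\]

{\bf Step 4: the far part.} Here we differentiate the Lagrangian formula. The $x$ derivative of the indicator function produces an integral over the sphere $|x-y|=t$. As in Step 1, it vanishes unless $m\preceq1$, and it is
\[
\preceq\ep_W(t^{-2}+t^{-1})\min(t^2,W^2)\preceq\ep_W\jp t^{-1}.
\]
For the other terms, Lemma \ref{LWlem} gives
\[
\big|\nabla_x\big[(1-\chi(R/\kappa))\LW[X]\big]\big|\preceq\one_{R\ge\kappa}\big(R^{-3}+R^{-2}m^{-2}+R^{-1}m^{-5/2}\big).
\]
By \eqref{ints}, their contribution is
\[
\preceq\ep_W\big(\jp t^{-3}\log(2+t)+\jp t^{-2}m^{-2}+\jp t^{-1}m^{-5/2}\big)\preceq\ep_W\jp t^{-1}m^{-3/2}.
\]
The domain of integration does not depend on $\eta$. By \eqref{LW2} and Lemma \ref{variation},
\[
\big|\partial_\eta\big[(1-\chi(R/\kappa))\LW[X]\big]\big|\preceq\one_{R\ge\kappa}(R^{-3}+R^{-2}+R^{-1})\,\dd\,e^{\lambda t}.
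\]
One more use of \eqref{ints} completes the proof.
\end{proof}

We sum in \eqref{rep} and use Lemma \ref{free}. The time derivative of $\widetilde G$ is given by the Maxwell equations, in which $|j|\lesssim\ep\jp{t+|x|}^{-3}$. We conclude that
\begin{equation}\label{Gfinal}
\|\widetilde G\|_{\mathcal G}\lesssim\ep,\qquad\|(\widetilde G^1-\widetilde G^0)(t)\|_{L^\infty}\lesssim\ep\,\dd\,e^{\lambda t}.
\end{equation}

\subsection{The bounds on $\widetilde b$}
Since $\jp{t-|z(t)|}\approx\jp t$, the function $h$ in \eqref{btilde} satisfies
\[
|h|\lesssim(\ep+\delta\|b\|_{\mathcal P})\jp t^{-2},\qquad|h^1-h^0|\lesssim\delta\,\dd\,e^{\lambda t}.
\]
Here we used \eqref{Gfinal}, the bound $|z^1-z^0|+|p^1-p^0|\lesssim\dd\,e^{\lambda t}$, and the fact that $\mathcal R$ is quadratic in $b$.

If $\ell=0$ then $\widetilde b=h$ and $|h'|\lesssim|\nabla_{t,x}\widetilde G|+|\widetilde G||b|\lesssim\ep\jp t^{-2}$. This gives the required bounds.

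If $\ell>0$, the only bounded solution of \eqref{btilde} is
\begin{equation}\label{future}
\widetilde b(t)=\int_t^\infty\exp\Big(-\int_t^s\frac{ds'}{\ell\jp{p(s')}}\Big)\frac{h(s)}{\ell\jp{p(s)}}\,ds.
\end{equation}
By the choice of $\lambda$, the exponential is at most $e^{-2\lambda(s-t)}$. Hence $\widetilde b$, and then also $\widetilde b'=(\widetilde b-h)/(\ell\jp p)$, satisfy \eqref{improved}. The difference $\widetilde b^1-\widetilde b^0$ is a bounded solution of \eqref{btilde} with $p=p^1$ and right-hand side
\[
h^1-h^0+\ell(\jp{p^1}-\jp{p^0})(\widetilde b^0)'=O(\delta\,\dd\,e^{\lambda t}).
\]
By \eqref{future}, $|\widetilde b^1-\widetilde b^0|\lesssim\delta\,\dd\,e^{\lambda t}$. This proves Proposition \ref{prop}, and with it Theorem \ref{main} (i).

\section{Modified scattering}\label{sec7}

Let $(f,G,z)$ be the solution just constructed. By Proposition \ref{escape}, a characteristic starting in $\Omega_W$ has a final velocity $U_\infty$, and
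\begin{equation}\label{first}
|X'-U_\infty|\preceq\jp t^{-1},\qquad|X-tU_\infty|\preceq\log(2+t).
\end{equation}
By \eqref{zb}, the same bounds hold for $z$ with a velocity $U_*$. By \eqref{esc}, the velocities $U_\infty$ lie in a compact subset, depending on $W$, of
\[
\mathcal U:=\{|U|<1,\ U\ne U_*\}.
\]

\subsection{The asymptotic field}

\begin{lemma}\label{asfield}
We have $t^2G(t,tU)=G_\infty(U)+O(\ep t^{-1/2})$ locally uniformly in $|U|<1$, and $t^2F(t,tU)=F_\infty(U)+O(t^{-1/2})$ locally uniformly in $\mathcal U$. The field $F_\infty$ is locally $1/2$-H\"older continuous on $\mathcal U$.
\end{lemma}

\begin{proof}
Let $|U|\le c_2<1$ and allow the constants to depend on $c_2$. By Lemma \ref{free}, $G^{\rm fr}$ contributes $O(\ep t^{-1/2})$. Let $G_{\infty,W}$ be the integral in \eqref{Finf} with $f_{0,W}$ in place of $f_0$. By \eqref{rep} it suffices to prove that, for $t\geq1$,
\begin{equation}\label{asW}
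|t^2G_W(t,tU)-G_{\infty,W}(U)|\preceq\ep_Wt^{-1/2}.
\end{equation}

By Lemma \ref{density}, the image of the measure $|f_{0,W}|\,dxdv$ under $X(t)/t$ has density $\preceq\ep_W$. In the limit, the same holds for its image under $U_\infty$. Also $|\mathbf C_{U_\infty}(U)|\preceq|U-U_\infty|^{-2}$. Together with Lemma \ref{field}, this shows that both terms in \eqref{asW} are $\preceq\ep_W$. We may therefore assume that $t$ exceeds any fixed power of $2W$. Then $I_W(t,tU)=0$, and all the retarded times below are $\gtrsim t$.

We compare $X$ with the line $s\mapsto sU_\infty$, along the segment of curves that joins them. The field of the line at $(t,tU)$ is $t^{-2}\mathbf C_{U_\infty}(U)$, and its value $R_\infty$ of $R$ satisfies $t|U-U_\infty|\lesssim R_\infty\preceq t|U-U_\infty|$. By \eqref{first} and Lemma \ref{LWlem}, $R$ varies by $\preceq\log t$ along the segment.

If $|U-U_\infty|\ge t^{-1/2}$ then $R\approx R_\infty$ along the segment. Since $R\le t$, \eqref{LW2} gives
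\[
|t^2\LW[X](t,tU)-\mathbf C_{U_\infty}(U)|\preceq t^2R_\infty^{-3}\log t\preceq t^{-1}|U-U_\infty|^{-3}\log t.
\]
These particles contribute $\preceq\ep_Wt^{-1}\log^2t$ to \eqref{asW}.

The remaining particles contribute $\preceq\ep_Wt^{-1/2}$ to $G_{\infty,W}$. They satisfy $R\preceq t^{1/2}$. By \eqref{change} and Lemma \ref{density}, their contribution to $t^2J_W$ is
\[
\preceq t^2\cdot\ep_Wt^{-3}\int_{|y|\preceq t^{1/2}}|y|^{-2}\,dy\preceq\ep_Wt^{-1/2}.
\]
This proves \eqref{asW}.

The same comparison applies to $\LW[z]$ when $U$ stays away from $U_*$, and it gives the statement for $F$. Finally, $|\nabla F(t,tU)|\lesssim t^{-5/2}$ locally in $\mathcal U$, so
\[
|F_\infty(U)-F_\infty(U')|\lesssim t^{-1/2}+t^{1/2}|U-U'|
\]
for nearby $U,U'$ and large $t$. We take $t=|U-U'|^{-1}$.
\end{proof}

\subsection{The trajectories}
From now on $W$ is fixed and constants may depend on it. Let $\mathcal B(U):=\mathcal A(F_\infty(U),U)$. By \eqref{tube}, \eqref{first} and Lemma \ref{asfield}, $X''=t^{-2}\mathcal B(U_\infty)+O(t^{-9/4})$. Therefore, uniformly on $\Omega_W$,
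\begin{equation}\label{second}
\begin{split}
X'&=U_\infty-t^{-1}\mathcal B(U_\infty)+O(t^{-5/4}),\\
X&=tU_\infty-\log t\ \mathcal B(U_\infty)+X_\infty+O(t^{-1/4}).
\end{split}
\end{equation}

For the charge we integrate \eqref{LD} over $[t,\infty)$. After an integration by parts, the term with the factor $\ell$ contributes $O(t^{-2})$. Lemma \ref{asfield} then gives
\[
z'=U_*-t^{-1}\mu\,\mathcal A(G_\infty(U_*),U_*)+O(t^{-5/4}),
\]
and \eqref{zas} follows.

\subsection{Convergence of the distribution function}
For large $t$ define on $\Omega_W$ the map
\[
\Psi_t:=\big(X(t)-t\hat V(t)+\log t\ \mathcal B(\hat V(t)),\ V(t)\big).
\]
It is continuous and injective. Let $g_W(t)$ be the left-hand side of \eqref{fas} with $f_W$ in place of $f$. Then $g_W(t)\circ\Psi_t=f_{0,W}$, and $g_W(t)$ vanishes outside $\Psi_t(\operatorname{supp}f_{0,W})$. By \eqref{second} and the H\"older continuity of $\mathcal B$, the maps $\Psi_t$ converge uniformly to
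\[
\Psi_\infty=\big(X_\infty+\mathcal B(U_\infty),\ \lim_{t\to\infty}V(t)\big).
\]

The limit is injective. Indeed, if two characteristics have the same image, then by \eqref{second} their difference satisfies $|D(s)|+s|D'(s)|=O(s^{-1/4})$. Let $S(T)$ be the supremum of this quantity over $s\ge T$. Integrating \eqref{Deq} from infinity gives $S(T)\lesssim T^{-1/2}S(T)$. So $D$ vanishes for large times, and hence for all times.

Set $f_{\infty,W}:=f_{0,W}\circ\Psi_\infty^{-1}$ on $\Psi_\infty(\Omega_W)$ and $f_{\infty,W}:=0$ elsewhere. We claim that $g_W(t)\to f_{\infty,W}$ pointwise. Let $\omega\in\Omega_W$, and let $\mathcal O\Subset\Omega_W$ be a ball centered at $\omega$. A continuous injective map has Brouwer degree $\pm1$ at the points of its image. By stability of the degree, $\Psi_\infty(\omega)\in\Psi_t(\mathcal O)$ for all large $t$. Since $\mathcal O$ is arbitrarily small, $g_W(t,\Psi_\infty(\omega))\to f_{0,W}(\omega)$. A point outside $\Psi_\infty(\Omega_W)$ has positive distance from the compact set $\Psi_\infty(\operatorname{supp}f_{0,W})$, so $g_W(t)$ vanishes there for large $t$. This proves the claim.

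For large $t$ the functions $g_W(t)$ are bounded and supported in a fixed compact set. Hence they converge in $L^k$ for $1\le k<\infty$. The norms $\|g_W(t)\|_{L^k}=\|f_{0,W}\|_{L^k}$ are summable in $W$, so \eqref{fas} holds with $f_\infty=\sum_Wf_{\infty,W}$. This completes the proof of Theorem \ref{main}.

\section{The attractive case}\label{sec8}

The sign of $Q$ was used only in section \ref{sec4}. For $Q<0$ we replace that section by the following lemma.

\begin{lemma}\label{attrlem}
There is a bounded open set $\Omega\supset\mathcal K$ such that, for $\delta$ small and any admissible pair, the characteristics starting in $\Omega$ are global and satisfy
\[
|V(t)|\lesssim1,\qquad|X(t)-z(t)|\gtrsim\jp t.
\]
\end{lemma}

\begin{proof}
By compactness it suffices to work near one escaping point. Its unperturbed characteristic $(\overline X,\overline V)$ satisfies $|\overline X-t\hat p_0|\gtrsim\jp t$, so the force on it is $O(\jp t^{-2})$. Hence $\overline V$ has a limit $v_\infty$, and $\overline X/t\to\hat v_\infty\ne\hat p_0$.

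Recall that $|z(t)-t\hat p_0|\lesssim\delta t$. If $\kappa$ is small and $\delta\ll\kappa$, all admissible pairs therefore satisfy $|K_F|\le C_1t^{-2}$ in the region $t\ge1$, $|x/t-\hat v_\infty|\le2\kappa$. Choose $T\geq1$ with $C_1/T<\kappa/2$ and
\[
|\overline V(T)-v_\infty|+|\overline X(T)/T-\hat v_\infty|<\kappa/2.
\]
Near the compact arc $\{(t,\overline X(t)):0\le t\le T\}$, the field $F$ differs from the unperturbed field by $O(\delta)$. So for small $\delta$ and nearby initial points, $(X,V)$ stays close to $(\overline X,\overline V)$ on $[0,T]$ and satisfies the same inequality at time $T$.

After time $T$, and as long as $|X/t-\hat v_\infty|\le2\kappa$, we have $|V-v_\infty|<\kappa$. This implies $|X/t-\hat v_\infty|<\kappa$. By continuity these bounds hold for all $t\ge T$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{attr}]
We use a single piece $f_{0,W}=f_0$, with $\Omega_W=\Omega$, $\ep_W=\ep$ and a fixed large $W$. Then $\preceq$ reduces to $\lesssim$. Lemma \ref{attrlem} gives all the conclusions of Proposition \ref{escape} except the bound on $H$, which is not used after section \ref{sec4}.

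Lemma \ref{encounter} was needed only in the proof of Lemma \ref{variation}. There we now take $\mathcal N=\jp t^{-1}|\xi|+|\zeta|$. By \eqref{tube}, $\mathcal N'\lesssim\jp t^{-1}\mathcal N+\dd\,e^{\lambda t}$, and so
\[
\mathcal N(t)\lesssim\int_0^t\jp{t-s}^C\,\dd\,e^{\lambda s}\,ds\lesssim\dd\,e^{\lambda t}.
\]
This bounds $\zeta$, and $|\xi'|\le|\zeta|$ then gives $|\xi|\lesssim\dd\,e^{\lambda t}$. Thus Lemma \ref{variation} holds. The rest of sections \ref{sec5}--\ref{sec7} applies without change.
\end{proof}

\end{document}
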